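\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Conjugate points and transport twistor spaces]{Conjugate points and holomorphic functions on transport twistor spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a dichotomy for the transport twistor space of a closed oriented surface of genus at least two. If the metric has no conjugate points, then every holomorphic differential is the leading term of a holomorphic function on the interior of twistor space, and holomorphic functions separate the points off the zero section. If it has conjugate points, then any two holomorphic functions are functionally dependent. For Anosov surfaces we show that the interior is holomorphically convex, which answers a question of Bohr, Lefeuvre and Paternain, and that the functions coming from invariant distributions are dense. As a byproduct, the twistor space of a non-trapping surface has Stein interior if and only if there are no conjugate points. This applies to all simple surfaces.
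\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a connected oriented Riemannian surface. Its \emph{transport twistor space}, introduced in \cite{BP}, is the unit disk bundle $Z\subset TM$, with a complex structure on the interior $Z^\circ$ that degenerates at the unit tangent bundle $SM$ in the direction of the geodesic vector field $X$. We identify $M$ with the zero section and write $\A(Z^\circ)$ for the algebra of holomorphic functions on $Z^\circ$. Each such function expands as
\begin{equation}\label{expansion}
f(x,rv)=\sum_{k\ge0}r^ku_k(x,v),\qquad (x,v)\in SM,\quad 0\le r<1,
\end{equation}
where $u_k$ is a vertical Fourier mode of degree $k$. The Cauchy--Riemann equations say that the formal sum $u=\sum u_k$ solves the transport equation $Xu=0$.

For closed $M$, Bohr, Lefeuvre and Paternain \cite[Theorem 1.1]{BLP} proved that $f\mapsto u$ identifies the subalgebra $\A_\pol(Z)$ of functions with polynomial growth at $SM$ with the flow-invariant distributions that have no negative modes. They also showed \cite[Theorem 1.2]{BLP} that $\A(Z^\circ)=\C$ for every metric on the sphere, computed the algebras of flat tori, and described $\A_\pol(Z)$ for non-hyperelliptic Anosov surfaces in terms of holomorphic differentials. They asked whether $Z^\circ$ is holomorphically convex for an Anosov surface. The extension of holomorphic differentials to invariant distributions is a key step in tensor tomography \cite{PSU14,Gui} and in marked length spectrum rigidity \cite{GLP}.

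In this article we find the exact condition on the metric under which holomorphic differentials extend to $Z^\circ$, and we answer the question on convexity.

\subsection{Algebras of holomorphic functions}
Let $\A^m(Z^\circ)$ be the ideal of functions with $u_k=0$ for $k<m$, and let $\A^m_\pol(Z)$ be its intersection with $\A_\pol(Z)$. For $f\in\A^m(Z^\circ)$, the leading mode $u_m$ lies in the space $\mathcal H_m$ of holomorphic $m$-differentials.

\begin{theorem}[Holomorphic functions detect conjugate points]\label{thmA}
Let $(M,g)$ be a closed oriented surface of genus at least two. The following are equivalent:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $(M,g)$ has no conjugate points;
\item for all $m\ge0$ the following sequence is exact:
\[0\to\A^{m+1}(Z^\circ)\to\A^m(Z^\circ)\to\mathcal H_m\to0;\]
\item for some $m\ge1$, the image of $\A^m(Z^\circ)\to\mathcal H_m$ has dimension at least two;
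\item $\A(Z^\circ)$ separates the points of $Z^\circ\setminus M$;
\item there are $f_1,f_2\in\A(Z^\circ)$ with $df_1\wedge df_2\not\equiv0$;
\item the universal cover of $Z^\circ$ is Stein.
\end{enumerate}
\end{theorem}

The exact sequence of \cite[Theorem 1.2(iii)]{BLP} is the version of (ii) for $\A_\pol(Z)$. Theorem \ref{thmA} shows that, once growth conditions are dropped, neither the Anosov property nor non-hyperellipticity is needed. It also shows that a single pair of conjugate points destroys the sequence for every $m\ge1$, with or without growth conditions.

The implication (v)$\Rightarrow$(i) rests on a regularity statement: every holomorphic function extends smoothly to the geodesics that have conjugate points (Theorem \ref{regularity}). For functions of polynomial growth this follows from \cite[Corollary 4.2]{BLP}. For (i)$\Rightarrow$(ii) we combine three ideas from tensor tomography: the duality argument of \cite{PSU14,PSU15}, the Pestov identity for a connection whose curvature has a sign \cite{PSU12}, and holomorphic integrating factors \cite{SU}.

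\subsection{Holomorphic convexity}
We give $\A(Z^\circ)$ the topology of locally uniform convergence and write $K$ for the Gaussian curvature.

\begin{theorem}[Holomorphic convexity]\label{thmB}
Let $(M,g)$ be a closed oriented surface.
\begin{enumerate}[label=\emph{(\roman*)}]
\item Suppose that $(M,g)$ is Anosov, or that $K\le0$ and $M$ has genus at least two. Then $Z^\circ$ is holomorphically convex, and its Remmert reduction contracts $M$ to a point and is an isomorphism elsewhere. Moreover, $\A^m_\pol(Z)$ is dense in $\A^m(Z^\circ)$ for all $m\ge0$. In particular $Z^\circ$ is convex with respect to $\A_\pol(Z)$, and $\A^m_\pol(Z)\to\mathcal H_m$ is onto.
\item If $(M,g)$ has conjugate points, then $Z^\circ$ is not holomorphically convex.
\end{enumerate}
\end{theorem}

The surjectivity in (i) can also be extracted from \cite{Gui} in the Anosov case, and it is contained in \cite[Theorem 1.1]{PSU15} when $K\le0$. For hyperbolic metrics $Z^\circ$ is a quotient of the bidisk, whose convexity and function theory were studied in \cite{DO,Ada}.

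A torus without conjugate points is flat \cite{Hopf}, and flat tori have holomorphically convex $Z^\circ$ \cite{BLP}. The $C^2$-interior of the set of metrics without conjugate points is the set of Anosov metrics \cite{Rug}. Hence:

\begin{corollary}
For a torus, $Z^\circ$ is holomorphically convex if and only if the metric is flat. A metric on a closed oriented surface is Anosov if and only if all $C^2$-nearby metrics have holomorphically convex $Z^\circ$.
\end{corollary}

One case remains undecided, and we leave it open.

\medskip
\noindent{\bf Question.} Let $(M,g)$ be a closed surface without conjugate points that is neither Anosov nor non-positively curved. Is $Z^\circ$ holomorphically convex, and is $\A_\pol(Z)$ dense in $\A(Z^\circ)$?
\medskip

Such metrics form a nowhere dense set in the $C^2$-topology. For them we prove Theorem \ref{thmA}, and also that $Z^\circ$ becomes Stein after removing the zero set of one holomorphic function (see the proof of Lemma \ref{L2}).

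\subsection{Non-trapping surfaces}
Call a surface without boundary \emph{non-trapping} if no maximal geodesic stays in a compact set for all positive times. Completeness is not assumed.

\begin{theorem}[Stein twistor spaces]\label{thmC}
Let $(M,g)$ be an oriented non-trapping surface. Then $Z^\circ$ is Stein if and only if $(M,g)$ has no conjugate points. In particular, the twistor space of every simple surface has Stein interior.
\end{theorem}

The analogy between simple surfaces and Stein surfaces was put forward in \cite{BP}, where the Stein property is proved for Euclidean domains. Embeddings $Z^\circ\to\C^2$ were constructed in \cite{BMP} for disks of nearly constant curvature and in \cite{MQ} for some non-simple disks. In \cite{BMP} the authors ask for separation of points beyond the perturbative setting. Theorem \ref{thmC} provides this for functions on $Z^\circ$, but makes no claim about smoothness up to the boundary.

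\subsection{Organisation of the article}
In \S\ref{s2} we compute the Levi form and collect the tools from complex analysis. Surfaces with conjugate points are treated in \S\ref{s3}. Surfaces without conjugate points are treated in \S\ref{s4}, which contains the proofs of Theorems \ref{thmA} and \ref{thmC}. Theorem \ref{thmB} is proved in \S\ref{s5}.

\section{Complex geometry near the unit tangent bundle}\label{s2}

Throughout, surfaces are connected, oriented and without boundary, and $\varphi_t$ is the geodesic flow. We abbreviate plurisubharmonic to \emph{psh}. A function is \emph{flat} at a point if its Taylor series there vanishes.

\subsection{An adapted frame}
We follow the conventions of \cite[\S\S2--3]{BLP}. The frame $X,H,V$ of $SM$ satisfies
\[[V,X]=H,\qquad[H,V]=X,\qquad[X,H]=KV,\]
and its dual coframe is $\alpha,\beta,\gamma$. Put $\eta_\pm=\frac12(X\mp iH)$, and let $C^\infty(M,\Omega_k)$ be the kernel of $V-ik$. Then $\eta_\pm$ shifts $k$ by $\pm1$, we have $\eta_+^*=-\eta_-$ and $[\eta_+,\eta_-]=\frac i2KV$, and $\mathcal H_m=C^\infty(M,\Omega_m)\cap\ker\eta_-$.

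Via $(x,v,\omega)\mapsto(x,\omega v)$, smooth functions on $Z^\circ$ correspond to smooth functions on $SM\times\D^\circ$ annihilated by $\mathbf V=V+i(\bar\omega\partial_{\bar\omega}-\omega\partial_\omega)$. The Cauchy--Riemann operators are $\omega^2\eta_++\eta_-$ and $\partial_{\bar\omega}$. The zero section and the fibres of $\pi\colon Z^\circ\to M$ are complex curves.

Setting $\omega=e^{-s}$, we identify $Z\setminus M$ with $SM\times[0,\infty)$. The $(0,1)$-vectors are then spanned by
\[E=e^{-s}\eta_++e^s\eta_-=\cosh s\,X+i\sinh s\,H,\qquad W=V+i\partial_s,\]
and
\begin{equation}\label{brackets}
\begin{gathered}
{}[E,W]=[\bar W,W]=0,\qquad[\bar E,E]=i\sinh(2s)KV,\\
[\bar W,E]=2\cosh s\,H-2i\sinh s\,X.
\end{gathered}
\end{equation}
The $(1,0)$-forms are spanned by $\theta_1=\sinh s\,\alpha+i\cosh s\,\beta$ and $\theta_2=\gamma+i\,ds$. The pull-back of the area form of $M$,
\[\varpi=\alpha\wedge\beta=\frac{i\theta_1\wedge\bar\theta_1}{\sinh2s},\]
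is a closed semipositive $(1,1)$-form on $Z^\circ$.

Since $d\alpha=\gamma\wedge\beta$ and $d\beta=\alpha\wedge\gamma$, we have
\begin{equation}\label{Theta}
\begin{gathered}
\Theta:=d(\cosh s\,\alpha+i\sinh s\,\beta)=i\theta_1\wedge\theta_2,\\
\Theta\wedge\bar\Theta=2\sinh(2s)\,\alpha\wedge\beta\wedge\gamma\wedge ds.
\end{gathered}
\end{equation}
So $\Theta$ is a nowhere vanishing holomorphic $2$-form on $Z^\circ\setminus M$ that restricts to $d\alpha$ on $SM$. Near $M$, the form $\Theta\wedge\bar\Theta$ is comparable to $|v|^{-4}$ times a smooth volume form, where $|v|=e^{-s}$. For $f_1,f_2\in\A(Z^\circ)$ the quotient
\[\{f_1,f_2\}:=(df_1\wedge df_2)/\Theta\]
therefore extends to an element of $\A(Z^\circ)$ that vanishes on $M$.

\subsection{The Levi form}

\begin{lemma}\label{levi}
For a smooth function $\psi$ on an open subset of $Z^\circ\setminus M$,
\begin{align*}
\ddb\psi(\bar E,E)&=\cosh^2s\,X^2\psi+\sinh^2s\,H^2\psi+\tfrac12\sinh(2s)K\partial_s\psi,\\
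\ddb\psi(\bar W,E)&=\bar WE\psi+2i\coth(2s)E\psi,\\
\ddb\psi(\bar W,W)&=V^2\psi+\partial_s^2\psi.
\end{align*}
\end{lemma}

\begin{proof}
For $(0,1)$-fields $A,B$ we have $\ddb\psi(\bar A,B)=\bar AB\psi-[\bar A,B]^{0,1}\psi$. By \eqref{brackets}, $[\bar E,E]^{0,1}=\frac i2\sinh(2s)KW$ and $[\bar W,E]^{0,1}=-2i\coth(2s)E$. Finally, $\bar EE=\cosh^2s\,X^2+\sinh^2s\,H^2+\frac i2\sinh(2s)KV$.
\end{proof}

In particular, on $Z^\circ\setminus M$,
\begin{equation}\label{logv}
i\ddb\log|v|^2=-K\varpi,\qquad i\ddb|v|^2=|v|^2(i\theta_2\wedge\bar\theta_2-K\varpi).
\end{equation}
At points of $M$, the form $i\ddb|v|^2$ is semipositive, and it is positive on the fibre direction, which is the kernel of $\varpi$. Hence on $Z^\circ$,
\begin{equation}\label{kahler}
i\ddb|v|^2+c\,\varpi>0\quad\text{wherever }c>\max(K,0).
\end{equation}

\begin{lemma}\label{barrier}
Let $y\in C^\infty(SM,\R)$ satisfy $y>0$ and $X^2y+Ky<0$ on a compact set $A\subset SM$. Then $-\log(sy)$ is strictly psh at the points of $A\times(0,s_0]$, for some $s_0>0$.
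\end{lemma}

\begin{proof}
Put $\lambda=-\log y$. By Lemma \ref{levi}, the Levi matrix in the frame $E,sW$ is
\[\begin{pmatrix}X^2\lambda-K&-iX\lambda\\ iX\lambda&1\end{pmatrix}+O(s).\]
The leading term has determinant $-(X^2y+Ky)/y>0$.
\end{proof}

\subsection{Almost holomorphic coordinates}
The next lemma is an approximate, semi-global version of the blow-down maps of \cite{LM,BMP}. Norms refer to the Hermitian metric for which $s^{-1}E$ and $W$ are orthonormal.

\begin{lemma}\label{coords}
Let $\B$ be a compact $3$-dimensional region immersed in $SM$. Let $p\colon\B\to\R^2$ be smooth, with $Hp$ and $Vp$ everywhere independent, and put
\[z=(z_1,z_2)=\sum_{n=0}^4\frac{(is)^n}{n!}V^np.\]
Consider a subset of $\B\times(0,1]$ on which $Xp$ and all its derivatives are $O(s^\infty)$. On this subset, for small $s$, the map $\partial z\colon T^{1,0}Z^\circ\to\C^2$ and its inverse are uniformly bounded. Moreover, for a smooth function $\Phi$ on an open subset of $\C^2$,
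\begin{align*}
\partial(\Phi\circ z)&=\textstyle\sum_j\Phi_j\,\partial z_j+O(s^4|\nabla\Phi|),\\
\ddb(\Phi\circ z)&=\textstyle\sum_{j,k}\Phi_{j\bar k}\,\partial z_j\wedge\overline{\partial z_k}+O(s^3|\nabla\Phi|+s^4|\nabla^2\Phi|).
\end{align*}
\end{lemma}

\begin{proof}
We have $Wz=s^4V^5p/4!$. Since $WEz=EWz=O(s^4)$ and $Ez|_{s=0}=Xp$, Taylor's formula gives
\[Ez=\sum_{n=0}^4\frac{(is)^n}{n!}V^nXp+s^5a,\]
with $a$ smooth up to $s=0$. Thus $\bar\partial z=O(s^4)$. By \eqref{brackets}, the brackets of $s^{-1}E$, $W$ and their conjugates have coefficients $O(s^{-1})$ in this frame, so $\ddb z=O(s^3)$. Finally, $s^{-1}\bar Ez=-2iHp+O(s)$ and $\bar Wz=2Vp+O(s)$. The two formulas follow from the chain rule.
\end{proof}

\subsection{Tools from complex analysis}
We use the following standard form of the maximum principle.

\begin{lemma}\label{maxp}
Near a point $q$ of a complex surface, let $\psi$ be psh with $\psi(q)>-\infty$, and let $h,\ell$ be smooth real functions.
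\begin{enumerate}[label=\emph{(\roman*)}]
\item If the Levi form of $\ell$ at $q$ is positive in some direction, then $\psi+\ell$ has no local maximum at $q$.
\item If $\partial h(q)\ne0$ and the Levi forms of $h$ and $\ell$ are positive on $\ker\partial h(q)$, then the restriction of $\psi+\ell$ to $\{h\ge h(q)\}$ has no local maximum at $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a small holomorphic disk through $q$ tangent to a positive direction of $\ell$, the circular means of $\psi+\ell$ exceed its value at $q$. This proves (i). For (ii), take the disk in the zero set of the holomorphic Levi polynomial of $h$ at $q$, on which $h\ge h(q)$ near $q$.
\end{proof}

We also use five classical results about a complex manifold $Y$.
\begin{enumerate}[label=(C\arabic*)]
\item If $Y$ has a continuous exhaustion function that is strictly psh outside a compact set, then $Y$ is holomorphically convex. Its Remmert reduction contracts the compact analytic subsets of positive dimension to finitely many points and is an isomorphism elsewhere \cite{Nar}.
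\item If $Y$ carries a strictly psh function, then every relatively compact, locally pseudoconvex open subset of $Y$ is Stein \cite{El}.
\item Let $(Y_a)_{a\in\R}$ be an increasing family of Stein open sets with union $Y$. If each $Y_a$ equals both $\bigcup_{a'<a}Y_{a'}$ and the interior of $\bigcap_{a'>a}Y_{a'}$, then $Y$ is Stein \cite{DG}.
\item An unramified Riemann domain over $\C^n$ is Stein if and only if minus the logarithm of its boundary distance is psh \cite{Oka}.
\item Let $Y$ be Stein of dimension $n$, with a K\"ahler form $\varkappa$, and let $\Phi$ be psh. Let $\xi$ be a $\bar\partial$-closed $(n,1)$-form in $L^2(e^{-\Phi})$, with $i\ddb\Phi\ge\varkappa$ near its support. Then $\xi=\bar\partial\xi'$ with $\|\xi'\|_{L^2(e^{-\Phi})}\le\|\xi\|_{L^2(e^{-\Phi})}$ \cite[\S\S4--5]{Dem}.
\end{enumerate}

\section{Surfaces with conjugate points}\label{s3}

Let $\U\subset SM$ be the set of vectors whose maximal geodesic contains a pair of conjugate points. It is open and invariant under the flow.

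\subsection{A regularity statement}
Fix $v_0\in\U$ and consider the Jacobi equation $\ddot y+Ky=0$ along its geodesic. For two independent real solutions $y,y'$, the argument of $y+iy'$ is strictly monotone. Two times are conjugate exactly when their arguments differ by a non-zero multiple of $\pi$. The range of the argument is thus an open interval of length greater than $\pi$. Hence there are times $t_0<0<t_1$ and a solution $y_1$ that is positive on $(t_0,t_1)$ and vanishes at $t_0$ and $t_1$. Let $I$ be a slightly larger compact interval, with $y_1<0$ on $\partial I$.

Let $\B=I\times\{|p|\le\eps\}$ be an immersed flow box, with $X=\partial_t$ and $v_0=(0,0)$. From $Xp=0$ we obtain $XVp=-Hp$ and $(X^2+K)Vp=0$. So $a\mapsto V(a\cdot p)$ identifies $\R^2$ with the solutions of the Jacobi equation. After a linear change of $p$, we have $Vp_1=y_1$ on $\{p=0\}$.

In the coordinates of Lemma \ref{coords}, the region over $\B$ is a wedge of opening greater than $\pi$. The next proposition is a version of Hartogs' phenomenon for such a wedge.

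\begin{proposition}\label{bounded}
Every $v_0\in\U$ has a neighbourhood $\mathcal N$ in $Z$ for which there is a compact set $C\subset Z^\circ$ with $\sup_{\mathcal N\cap Z^\circ}\psi\le\max_C\psi$ for all psh functions $\psi$ on $Z^\circ$. In particular, if $\U\neq\emptyset$ then $Z^\circ$ is not holomorphically convex.
\end{proposition}

\begin{proof}
We have $\Re z=p+O(s^2)$ and $\Im z=sVp+O(s^3)$. Take $\eps$ small and then $s_1\ll\eps^2$. For $a\in\R^2$ with $|a|\le\eps/2$, consider on $\B\times[0,s_1]$ the function
\[h=\Im z_1-|\Re z-a|^2+2(\Im z_2)^2.\]
We have $h\le0$ on all faces of this box except $s=s_1$. Indeed, this is clear for $s=0$. For $t\in\partial I$ we have $h\le-cs+O(s^2)$ with $c>0$, and for $|p|=\eps$ we have $h\le O(s_1)-\eps^2/16$.

As a function on $\C^2$, $h$ has Levi form $\frac12(|dz_2|^2-|dz_1|^2)$, and $\partial h=\frac1{2i}dz_1+O(\eps)$. By Lemma \ref{coords}, on $\B\times(0,s_1]$ we therefore have $\partial h\ne0$, and the Levi form of $h$ is positive on $\ker\partial h$.

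For $\delta>0$, the set $\{h\ge\delta\}$ is compact, lies in $\{s>0\}$, and meets the boundary of the box only at $s=s_1$. By Lemma \ref{maxp}(ii), the maximum of $\psi+\delta h$ over this set is attained at $s=s_1$, unless it is $-\infty$. Letting $\delta\to0$ gives $\psi\le\max_C\psi$ on $\{h>0\}$, where $C$ is the image of $\B\times\{s_1\}$.

Finally, $\Im z_1>0$ at every point of $Z^\circ$ near $v_0$. Such a point lies in $\{h>0\}$ if we take $a$ to be its value of $\Re z$.
\end{proof}

\begin{theorem}\label{regularity}
Every $f\in\A(Z^\circ)$ extends smoothly to $Z^\circ\cup\U$, and its boundary value satisfies $Xu=0$ on $\U$.
\end{theorem}

\begin{proof}
Use local coordinates $(x,\theta)$ on $\U$ with $V=\partial_\theta$. By Proposition \ref{bounded}, $f$ is locally a bounded holomorphic function of $\theta+is$. It therefore has a weak limit $u\in L^\infty_{\mathrm{loc}}(\U)$ as $s\to0$, and $Ef=0$ gives $Xu=0$.

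Let $\varrho$ be a cut-off function, and extend it almost analytically in $\theta+is$. Stokes' formula shows that $\widehat{\varrho u}(\xi)=O(|\xi_\theta|^{-\infty})$ for $\xi_\theta<0$, uniformly in $\xi_x$. So the wavefront set of $u$ lies in $\{\xi(V)\ge0\}$.

On $\B$, the function $u$ depends only on $p$. If $u$ were singular at $v_0$, its wavefront set would contain a covector $a\cdot dp$, with fixed $a\ne0$, along all of $I\times\{0\}$. But $V(a\cdot p)$ is a non-trivial solution of the Jacobi equation, so it changes sign on $I$ by Sturm's theorem. Hence $u$ is smooth on $\U$.

Locally, choose a smooth extension $\tilde u$ of $u$ such that $W\tilde u$ is flat on $s=0$. Extend $f-\tilde u$ by zero to $s<0$. As its boundary value is zero, its image under $W=\partial_\theta+i\partial_s$ is smooth across $s=0$. The wavefront set of a distribution with smooth image under $W$ is invariant under translation in $\theta+is$ \cite[\S26.2]{Hor}. Since $f-\tilde u$ vanishes for $s<0$, it is smooth.
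\end{proof}

\subsection{Unique continuation from a closed geodesic}

\begin{lemma}\label{ucp}
Let $L>0$, and suppose that $\varphi_L$ has the same Taylor series as the identity at $v_0\in SM$. Then $v_0\in\U$. If the boundary value of $f\in\A(Z^\circ)$ is flat at $v_0$, then $f\equiv0$.
\end{lemma}

\begin{proof}
As $d\varphi_L$ fixes the vertical vector at $v_0$, the times $0$ and $L$ are conjugate. So $v_0\in\U$. By Theorem \ref{regularity} and the equation $\partial_sf=iVf$, the function $f$ is smooth near the orbit of $v_0$ and flat along it, in all four variables.

Let $\B$ be a thin immersed tube around the closed curve $\R/L\mathbb Z\ni t\mapsto\varphi_t(v_0)$. Transport coordinates on a transversal at $v_0$ once around the tube by the flow. This gives first integrals with two determinations near $v_0$, whose difference is flat on the orbit. Patching them with a cut-off yields $p\colon\B\to\R^2$ such that the orbit is $\{p=0\}$, the function $Xp$ is flat on the orbit, and $Hp,Vp$ are independent. Lemma \ref{coords} then applies on every region of the form $\{|p|\le Cs\}$.

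Put $\zeta=z_1+iz_2$ and $\zeta'=z_1-iz_2$. Viewing $p$ as the complex number $p_1+ip_2$, we have
\begin{equation}\label{zeta}
\zeta=p+isVp+O(s^2),\qquad\overline{\zeta'}=p-isVp+O(s^2).
\end{equation}
Fix a small $s_1$. For small $r>0$, define on $\B\times(0,s_1]$
\begin{gather*}
h=\log|\zeta/2\zeta'|^2+|\zeta|^2,\qquad\ell=-\log|\zeta|^2+|\zeta|^2,\\
Y=\{0<|\zeta|\le r,\ h\ge0\},
\end{gather*}
with $h=+\infty$ where $\zeta'=0$. On $Y$ we have $|\zeta'|\le\frac34|\zeta|$, so \eqref{zeta} gives $s\asymp|\zeta|$ and $|p|=O(s)$. Hence $Y$ avoids the boundary of $\B\times(0,s_1]$, the sets $Y\cap\{|\zeta|\ge\delta\}$ are compact, and $f=O(|\zeta|^\infty)$ on $Y$. Also, $Y$ has interior points, namely those near $v_0$ with $p=isVp(v_0)$ and $s$ small.

By Lemma \ref{coords}, the Levi form of $\ell$ on $Y$ is $|\partial\zeta|^2+O(s^2)$. The same holds for $h$ on $Y\cap\{h=0\}$, where $|\zeta'|\asymp|\zeta|$ and
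\[\partial h=\partial\zeta/\zeta-\partial\zeta'/\zeta'+O(s).\]
So $|\partial\zeta|$ is bounded below on the unit vectors of $\ker\partial h$. For $r$ small, both Levi forms are therefore positive on $\ker\partial h$ along $Y\cap\{h=0\}$, and the Levi form of $\ell$ has a positive direction everywhere on $Y$.

Suppose $f\not\equiv0$. For each $n\ge1$, the function $\log|f|+n\ell$ tends to $-\infty$ on $Y$ as $\zeta\to0$, so it has a finite maximum on $Y$. By Lemma \ref{maxp}, this maximum is attained at $|\zeta|=r$. Thus
\[\log|f|\le C-n\big(\ell-\ell|_{|\zeta|=r}\big)\quad\text{on }Y,\]
with $C$ independent of $n$. Since $\ell$ is strictly decreasing in $|\zeta|$, letting $n\to\infty$ shows that $f$ vanishes on an open set. This is a contradiction.
\end{proof}

\subsection{Functional dependence}

\begin{theorem}\label{dependence}
If $(M,g)$ is closed and has conjugate points, then $df_1\wedge df_2\equiv0$ for all $f_1,f_2\in\A(Z^\circ)$.
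\end{theorem}

\begin{proof}
Suppose that $J=\{f_1,f_2\}\not\equiv0$. By Theorem \ref{regularity}, the functions $f_1,f_2,J$ have smooth invariant boundary values $u_1,u_2,J$ on $\U\neq\emptyset$. By \eqref{Theta}, $du_1\wedge du_2=J\,d\alpha$. Put $u=(u_1,u_2)$. Since $d\alpha$ is an area form on any small transversal $\Sigma\subset\U$, there is $c>0$ with
\begin{equation}\label{immersion}
|du_q(\xi)|\ge c\,|J(q)|\,|\xi|,\qquad q\in\Sigma,\ \xi\in T_q\Sigma.
\end{equation}

\emph{Step 1. An open set of closed geodesics.} The function $J$ does not vanish identically on $\U$. Otherwise Schwarz reflection in the fibres would make it vanish on an open subset of $Z^\circ$. By \eqref{immersion}, there is an open transversal $\Sigma\subset\U$ on which $u$ is injective.

By Poincar\'e recurrence some point of $\Sigma$ returns to $\Sigma$, so all nearby points $q$ return at a smooth time $\tau(q)>0$. As $u$ is invariant, $\varphi_{\tau(q)}(q)=q$. Differentiating this identity and applying the invariant form $\alpha$ gives $d\tau=0$. Hence, for some $L>0$, the interior $\mathcal O$ of the fixed point set of $\varphi_L$ is non-empty. Note that $\mathcal O$ is flow-invariant.

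\emph{Step 2. All geodesics are closed.} Suppose that $\mathcal O\ne SM$. The fixed point set is closed, so $\overline{\mathcal O}\ne SM$. Hence there is a small open ball, disjoint from $\overline{\mathcal O}$, whose boundary contains a point $v_0\in\overline{\mathcal O}$. At $v_0$ the map $\varphi_L$ has the Taylor series of the identity. By Lemma \ref{ucp}, $v_0\in\U$ and $J$ is not flat at $v_0$.

Let $\Sigma$ be a transversal at $v_0$, with coordinates $q$ centred at $v_0$. Let $R(q)=\varphi_{\tau(q)}(q)$ be the return map with $\tau(0)=L$. Then $R(q)-q=O(|q|^\infty)$. Projecting the ball along the flow, we find an open sector $S\subset\Sigma$ with vertex $0$ that is disjoint from $\mathcal O$. After shrinking $S$, the leading Taylor term of $J|_\Sigma$ gives $|J(q)|\ge c|q|^d$ on $S$, for some $d\ge0$. Since $u\circ R=u$, Taylor's formula and \eqref{immersion} yield
\[|q|^d\,|R(q)-q|\le C|R(q)-q|^2,\qquad q\in S.\]
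So $R(q)=q$ for all small $q\in S$. As in Step 1, $\tau$ is constant there, and hence equal to $L$. These points then lie in $\mathcal O$, a contradiction.

\emph{Step 3. Conclusion.} We have shown that $\varphi_L$ is the identity, so every geodesic has a conjugate point at time $L$. The universal cover of $M$ is then compact, and $M$ is a sphere. But in that case $\A(Z^\circ)=\C$ by \cite[Theorem 1.2(i)]{BLP}, contradicting $J\not\equiv0$.
\end{proof}

\section{Surfaces without conjugate points}\label{s4}

In this section $(M,g)$ has no conjugate points and is either closed or non-trapping. Norms and inner products are those of $L^2(SM)$.

\subsection{A twisted Pestov identity}

\begin{lemma}\label{super}
If $M$ is non-trapping and $A\subset SM$ is compact, then there is $y\in C^\infty(SM,\R)$ with $y>0$ and $X^2y+Ky<0$ on $A$.
\end{lemma}

\begin{proof}
Given $v\in A$, choose $t_-<0<t_+$ with $\varphi_{t_\pm}(v)\notin A$. The Jacobi equation has a positive solution on $[t_-,t_+]$, and a small perturbation gives $y_0>0$ with $\ddot y_0+Ky_0<0$. In a thin embedded flow box around this segment, put $y_v=y_0(t)\varrho_1(t)\varrho_2(p)$. Here the cut-offs are non-negative, $\varrho_2(0)=1$, and $\varrho_1=1$ except near the ends of the box, which lie outside $A$. Then $y_v\ge0$ and $(X^2+K)y_v\le0$ on $A$, with strict inequalities near $v$. Take a finite sum of such functions.
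\end{proof}

\begin{lemma}\label{index}
Let $T=X+ia$ with $a\in C^\infty(SM,\R)$. Then
\[Q(w):=\|Tw\|^2-(Kw,w)\ge0\quad\text{for all }w\in C_c^\infty(SM).\]
\end{lemma}

\begin{proof}
If $M$ is non-trapping, take $y$ from Lemma \ref{super} for the support of $w$, and put $r=Xy/y$. Then $Xr+r^2\le-K$ on this support, so
\[0\le\|Tw-rw\|^2=\|Tw\|^2+((Xr+r^2)w,w)\le Q(w).\]
If $M$ is closed, fix a non-zero real $\varrho\in C_c^\infty(\R)$. Along the geodesic of $v$, the index form is non-negative on the function
\[t\mapsto\varrho(t/R)\,w(\varphi_tv)\exp\Big(i\int_0^ta(\varphi_{t'}v)\,dt'\Big).\]
Integrating over $v\in SM$ gives $Q(w)\ge-CR^{-2}\|w\|^2$. Let $R\to\infty$.
\end{proof}

For $\sigma\in C^\infty(M,\R)$, define $\mu_\pm=\eta_\pm\pm(\eta_\pm\sigma)$, where the last term acts by multiplication. We write $\Delta\sigma=(X^2+H^2)\sigma$ for the Laplacian.

\begin{proposition}\label{solve}
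Let $n\ge0$ and suppose that $F:=-(nK+\Delta\sigma)\ge0$. For every compactly supported $b\in C^\infty(M,\Omega_n)$ there is $f\in C^\infty(Z^\circ)$ with $f(x,rv)=r^nb(x,v)+O(r^{n+2})$ and
\[Wf=0,\qquad(e^{-s}\mu_++e^s\mu_-)f=e^{(1-n)s}\mu_-b.\]
\end{proposition}

\begin{proof}
Put $T=\mu_++\mu_-=X-i(H\sigma)$ and $N=-iV-n$. We have $\mu_+^*=-\mu_-$ and $[\mu_+,\mu_-]=\frac12(F-KN)$. So for a compactly supported mode $w_k$ with $Nw_k=jw_k$,
\[2\big(\|\mu_+w_k\|^2-\|\mu_-w_k\|^2\big)=((F-jK)w_k,w_k).\]
Let $w$ be a finite sum of smooth compactly supported modes of degree $k\ge n+1$. Expand $\|NTw\|^2-\|Tw\|^2-\|TNw\|^2$ into modes. The mixed terms cancel, and $w_k$ contributes $2j(\|\mu_+w_k\|^2-\|\mu_-w_k\|^2)$. Hence
\[\|NTw\|^2-\|Tw\|^2=Q(Nw)+(FNw,w)\ge0.\]
As $Tw$ only has modes of degree at least $n$, this reads
\[\|(Tw)_n\|^2\le\sum_{k\ge n+2}\big((k-n)^2-1\big)\|(Tw)_k\|^2.\]

It follows that $((Tw)_k)_{k\ge n+2}\mapsto-(Tw,b)$ is a well-defined functional, bounded for the norm on the right. By the Riesz representation theorem there are $L^2$ modes $u_k$, $k\ge n+2$, with
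\[\sum_{k\ge n+2}\frac{\|u_k\|^2}{(k-n)^2-1}\le\|b\|^2,\]
such that $u=b+\sum_{k\ge n+2}u_k$ satisfies $(Tw,u)=0$ for all $w$ as above. Thus $(Tu)_k=0$ for $k\ge n+1$, and inspecting the remaining modes gives $Tu=\mu_-b$.

The series $f=\omega^nb+\sum_{k\ge n+2}\omega^ku_k$ converges in $L^2_{\mathrm{loc}}(SM\times\D^\circ)$ and solves
\[(\omega^2\mu_++\mu_-)f=\omega^n\mu_-b,\qquad\partial_{\bar\omega}f=0,\qquad\mathbf Vf=0.\]
This system is elliptic for $|\omega|<1$, so $f$ is smooth. It descends to the required function on $Z^\circ$.
\end{proof}

\subsection{Potentials and holomorphic differentials}

\begin{lemma}\label{potential}
For $b\in C_c^\infty(M,\R)$ there is $G_b\in C^\infty(Z^\circ)$ with $G_b|_M=b$ and
\[WG_b=0,\qquad EG_b=e^s\eta_-b-e^{-s}\eta_+b.\]
The function $\phi_b=2\Re G_b$ satisfies $i\ddb\phi_b=(\Delta b)\,\varpi$.
\end{lemma}

\begin{proof}
Take $f$ from Proposition \ref{solve} with $n=0$ and $\sigma=0$, and put $G_b=2f-b$. This gives the first claims. The real form $\vartheta=(Hb)\alpha-(Xb)\beta$ is the pull-back of a $1$-form on $M$, and $d\vartheta=-(\Delta b)\varpi$. We have $\vartheta(W)=0$ and
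\[i\vartheta(E)=\sinh s\,Xb+i\cosh s\,Hb=EG_b.\]
So $\bar\partial G_b=i\vartheta^{0,1}$, and $\ddb\phi_b=i\partial\vartheta^{0,1}+i\bar\partial\vartheta^{1,0}=i(d\vartheta)^{1,1}$.
\end{proof}

If $M$ is closed of genus at least two, the mean curvature value $\bar K=2\pi\chi(M)/\mathrm{Area}(M)$ is negative. We then fix $\sigma_0\in C^\infty(M,\R)$ with $K+\Delta\sigma_0=\bar K$.

\begin{proposition}\label{extend}
If $M$ is closed of genus at least two, then $\A^m(Z^\circ)\to\mathcal H_m$ is onto for all $m\ge0$.
\end{proposition}

\begin{proof}
Let $q\in\mathcal H_m$. Apply Proposition \ref{solve} with $n=m$, $\sigma=m\sigma_0$ and $b=e^\sigma q$. Here $F=-m\bar K\ge0$ and $\mu_-b=e^\sigma\eta_-q=0$. By Lemma \ref{potential},
\[e^{-s}\mu_++e^s\mu_-=E-(EG_\sigma).\]
So $e^{-G_\sigma}f$ is annihilated by $E$ and $W$. It is therefore holomorphic, and its leading term is $r^mq$.
\end{proof}

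\begin{lemma}\label{independent}
Let $m\ge1$. If $f_1,f_2\in\A^m(Z^\circ)$ have linearly independent leading modes $q_1,q_2\in\mathcal H_m$, then $df_1\wedge df_2\not\equiv0$.
\end{lemma}

\begin{proof}
Near a point of $M$ with $q_2\ne0$, choose holomorphic coordinates $(\zeta,\nu)$ with $M=\{\nu=0\}$ and $f_2=\nu^m$. The function $f_1/f_2$ is holomorphic and restricts on $M$ to the non-constant function $q_1/q_2$. Hence $\partial_\zeta f_1\not\equiv0$.
\end{proof}

\subsection{The Stein property}

\begin{proof}[Proof of Theorem \ref{thmC}]
If there are conjugate points, then $Z^\circ$ is not Stein by Proposition \ref{bounded}. Assume that there are none. As $M$ is an open Riemann surface, it has a smooth exhaustion function $b_0$ with $\Delta b_0>0$. Let $D\Subset D'\Subset M$ be open sets.

\emph{Step 1. A strictly psh function over $D'$.} Cutting off a large multiple of $b_0$, we obtain $b\in C_c^\infty(M,\R)$ with $\Delta b>\max(K,0)$ on $\overline{D'}$. By Lemma \ref{potential} and \eqref{kahler}, $|v|^2+\phi_b$ is strictly psh on $\pi^{-1}(D')$.

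By Lemmas \ref{super} and \ref{barrier}, some $\psi=-\log(sy)$ is psh over $\overline{D'}$ for $0<s\le s_0$. Choose a smooth convex non-decreasing function $\lambda\ge0$ that tends to $+\infty$ and vanishes on all values taken by $\psi$ for $s_0/2\le s\le s_0$. Extend $\lambda(\psi)$ by zero to $s\ge s_0$. Then
\[\Psi=\exp(|v|^2+\phi_b)+\lambda(\psi)\]
is strictly psh on $\pi^{-1}(D')$ and tends to $+\infty$ uniformly as $s\to0$.

\emph{Step 2. The set $\pi^{-1}(D)$ is Stein.} Let $B\subset Z^\circ$ be a coordinate ball. The open set $B\cap\pi^{-1}(D)$ is the intersection of the sets $B\setminus\pi^{-1}(x)$ over $x\notin D$. Each of these is pseudoconvex, because the fibres are complex curves. So $\pi^{-1}(D)$ is locally pseudoconvex.

The sets $\pi^{-1}(D)\cap\{\Psi<a\}$ are thus locally pseudoconvex and relatively compact in $\pi^{-1}(D')$. They are Stein by (C2). As $\Psi$ has no local maxima, (C3) shows that $\pi^{-1}(D)$ is Stein.

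\emph{Step 3. Exhaustion.} As $b_0$ has no local maxima, (C3) also applies to the Stein open sets $\pi^{-1}(\{b_0<a\})$. Their union is $Z^\circ$.
\end{proof}

\subsection{Separation of points}\label{sep}
Now let $M$ be closed of genus at least two. Its universal cover is non-trapping, since all its geodesics are minimising. The universal cover of $Z^\circ$ is the interior of the twistor space of this cover, so it is Stein by Theorem \ref{thmC}.

Fix a constant $c>\max(K,0)$ and put
\[\varkappa=i\ddb|v|^2+c\,\varpi,\qquad\chi=|v|^2+\frac c{|\bar K|}\big(\log|v|^2-\phi_{\sigma_0}\big).\]
By \eqref{kahler}, $\varkappa$ is a K\"ahler form on $Z^\circ$. By \eqref{logv} and Lemma \ref{potential}, $i\ddb\chi=\varkappa$ on $Z^\circ\setminus M$. So $\chi$ is psh on $Z^\circ$, with a logarithmic pole along $M$.

\begin{lemma}\label{L2}
Let $\Phi$ be psh on $Z^\circ$, and let $\tau\in C^\infty(Z^\circ)$ be such that $\bar\partial\tau$ has compact support $S\subset Z^\circ\setminus M$. Suppose that $\Phi$ is bounded and $i\ddb\Phi\ge\varkappa$ near $S$. Then there is $f\in\A(Z^\circ)$ with
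\[\int|f-\tau|^2e^{-\Phi}\,\Theta\wedge\bar\Theta\le C\int|\bar\partial\tau|^2_\varkappa\,e^{-\Phi}\,\Theta\wedge\bar\Theta,\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
As $\dim\mathcal H_1\ge2$, Proposition \ref{extend} and Lemma \ref{independent} give $f_1,f_2\in\A(Z^\circ)$ with $J=\{f_1,f_2\}\not\equiv0$. The set $Y=\{J\ne0\}$ is disjoint from $M$, and $(f_1,f_2)$ makes it an unramified Riemann domain over $\C^2$.

The preimage $\tilde Y$ of $Y$ in the universal cover of $Z^\circ$ is the complement of a hypersurface in a Stein manifold, hence Stein. Balls are simply connected, so the boundary distance of the Riemann domain $\tilde Y$ is the lift of that of $Y$. Applying (C4) in both directions, we find that $Y$ is Stein.

Now apply (C5) on $Y$ to $\bar\partial\tau\wedge\Theta$, and write the solution as $(\tau-f)\Theta$. Then $f$ is holomorphic on $Y$ and satisfies the estimate. It is locally square integrable on $Z^\circ$, so it extends holomorphically across $\{J=0\}$.
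\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The implication (i)$\Rightarrow$(ii) is Proposition \ref{extend}, and (ii)$\Rightarrow$(iii) holds because $\dim\mathcal H_1\ge2$. The implication (iii)$\Rightarrow$(v) is Lemma \ref{independent}, whose proof uses no assumption on the metric, and (v)$\Rightarrow$(i) is Theorem \ref{dependence}. The equivalence of (i) and (vi) follows from Theorem \ref{thmC} and from Proposition \ref{bounded} applied to the universal cover.

For (i)$\Rightarrow$(iv), let $q_1\ne q_2$ be points of $Z^\circ\setminus M$. Take holomorphic coordinates $\zeta^{(j)}$ centred at $q_j$, and cut-offs $\varrho_j$ equal to $1$ near $q_j$, with small disjoint supports. For large $B$, Lemma \ref{L2} applies to
\[\tau=\varrho_1,\qquad\Phi=B\chi+2\sum_{j=1,2}\varrho_j\log|\zeta^{(j)}|^2.\]
As $e^{-\Phi}$ is not integrable near $q_j$, the resulting function has $f(q_1)=1$ and $f(q_2)=0$.

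Finally, assume (iv). Then there are $f_1\in\A(Z^\circ)$ and a point of $Z^\circ\setminus M$ where $df_1\ne0$. If (v) failed, every holomorphic function would be constant on the local level curve of $f_1$ through that point, contradicting (iv).
\end{proof}

\section{Holomorphic convexity}\label{s5}

Part (ii) of Theorem \ref{thmB} is contained in Proposition \ref{bounded}. In this section we assume the hypotheses of part (i). Then $M$ has no conjugate points \cite{Kl} and has genus at least two, so the results of \S\ref{sep} apply.

\subsection{A plurisubharmonic exhaustion}

\begin{proposition}\label{exhaustion}
There is a continuous psh function $\rho$ on $Z^\circ$ that is constant near $M$ and satisfies $\rho=\log(1/s)+O(1)$ as $s\to0$.
\end{proposition}

\begin{proof}
It suffices to find a smooth psh function $\psi=\log(1/s)+O(1)$ on a collar $\{0<s\le s_0\}$. We can then take $\rho=\max(\psi,a_0)$ with $a_0$ large, extended by the constant $a_0$. If $K\le0$, then $\psi=-\log s$ is psh by Lemma \ref{levi}.

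Suppose that $(M,g)$ is Anosov. The slopes of the stable and unstable bundles are continuous functions $r_-<r_+$ on $SM$ that are differentiable along the flow and solve $Xr+r^2+K=0$ \cite{Eb}. The function $y_0=(r_+-r_-)^{-1/2}$ satisfies $Xy_0=\frac12(r_++r_-)y_0$, and therefore
\[X^2y_0+Ky_0=-\tfrac14(r_+-r_-)^2y_0<0.\]
To smooth $y_0$, first fix a mollifier $\varrho\in C_c^\infty(\R)$ so concentrated that $\int\varrho(t)\,y_0\circ\varphi_t\,dt$ satisfies the same two strict inequalities as $y_0$. Then replace $y_0$ in this integral by a uniformly close smooth function. Derivatives along $X$ fall on $\varrho$, so the resulting $y\in C^\infty(SM)$ satisfies $y>0$ and $X^2y+Ky<0$. By Lemma \ref{barrier} we may take $\psi=-\log(sy)$.
\end{proof}

\subsection{Convexity and approximation}

\begin{proof}[Proof of Theorem \ref{thmB}(i)]
\emph{Step 1. Convexity.} The function $e^\chi+\rho$ is a continuous exhaustion that is strictly psh on $Z^\circ\setminus M$. By (C1), $Z^\circ$ is holomorphically convex. The psh function $\chi$ is constant on every irreducible compact curve, and it is strictly psh off $M$. So $M$ is the only such curve, which gives the description of the Remmert reduction.

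\emph{Step 2. Approximation.} Let $f\in\A^m(Z^\circ)$ and $a>a_0+1$. For large $A$, define a psh function by
\[\Phi_0=\begin{cases}\chi&\text{on }\{\rho\le a+1\},\\ \max\big(\chi,A(\rho-a-2)\big)&\text{on }\{a+1\le\rho\le a+3\},\\ A(\rho-a-2)&\text{on }\{\rho\ge a+3\}.\end{cases}\]
Let $\varrho$ be a cut-off that equals $1$ near $\{\rho\le a\}$ and is supported in $\{\rho<a+1\}$. Fix a large $B\ge1$, and for $j\ge1$ apply Lemma \ref{L2} with
\[\tau=\varrho f,\qquad\Phi_j=B\Phi_0+j\max(\rho-a+1,0).\]
On the support of $\bar\partial\tau$ we have $\Phi_j\ge B\chi+j$. So we obtain $f_j\in\A(Z^\circ)$ with
\begin{equation}\label{approx}
\int|f_j-\varrho f|^2e^{-\Phi_j}\,\Theta\wedge\bar\Theta\le C'e^{-j},
\end{equation}
where $C'$ is independent of $j$. On $\{\rho<a-1\}$ we have $\Phi_j=B\chi$ and $\varrho=1$, so $f_j\to f$ locally uniformly there. For $B$ large, the pole of $\chi$ forces $f_j-f$ to vanish to order greater than $m$ along $M$. Thus $f_j$ lies in $\A^m(Z^\circ)$ and has the same $m$-th mode as $f$.

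\emph{Step 3. Polynomial growth.} Near $SM$ we have $\varrho=0$ and $\Phi_j\le n\log(1/s)$ for some $n=n(j)$. Let $u_k$ be the modes of $f_j$. By \eqref{approx}, \eqref{Theta} and Parseval's identity,
\[\sum_{k\ge0}\|u_k\|^2\int_0^1e^{-2ks}s^{n+1}\,ds<\infty.\]
Hence $\|u_k\|$ grows at most polynomially in $k$, and $\sum u_k$ is an invariant distribution without negative modes. By \cite[Theorem 1.1]{BLP} it is the trace of a function in $\A_\pol(Z)$. That function has the same expansion \eqref{expansion} as $f_j$, so $f_j\in\A^m_\pol(Z)$.

Since $a$ is arbitrary, $\A^m_\pol(Z)$ is dense in $\A^m(Z^\circ)$. In particular, compact sets have the same hulls with respect to $\A_\pol(Z)$ and $\A(Z^\circ)$. Finally, $f_j$ and $f$ have the same $m$-th mode, so Proposition \ref{extend} shows that $\A^m_\pol(Z)\to\mathcal H_m$ is onto.
\end{proof}

\end{document}
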